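\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[centering,width=140mm,height=21cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\calY}{{\mathcal Y}}
\newcommand{\dd}{{\mathbf d}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\renewcommand{\theenumi}{(\alph{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
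\theoremstyle{remark}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Algebraic hyperbolicity of complete intersections]
  {Algebraic hyperbolicity of very general complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{\emph{2020 Mathematics Subject Classification:} 14J70, 14M10, 32Q45}
\keywords{Algebraic hyperbolicity, complete intersections, Lang's conjecture}

\begin{abstract}
  We prove that a very general complex complete intersection of dimension at
  least $2$ is algebraically hyperbolic if and only if it is of general type
  and contains no line. In particular, the very general sextic threefold is
  algebraically hyperbolic, which settles the remaining case for hypersurfaces.
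  To bound the degree of the conormal bundle of a subvariety, we show that its
  part of large slope is supported on a line or a conic, and estimate the height
  of this support. As a further application, we obtain Lang's conjecture on
  subvarieties not of general type for very general $m$-dimensional complete
  intersections with canonical bundle $\calO(\kappa)$ and $2\kappa\ge m$, and
  for very general hypersurfaces in $\PP^n$ of degree at least $3n/2$.
\end{abstract}

\maketitle

\section{Introduction}

A complex projective variety $X$ is called \emph{algebraically hyperbolic} if
there is an $\epsilon>0$ such that
  \[ 2g(C)-2 \ge \epsilon\cdot\deg C \]
for every integral curve $C\subset X$, where $g(C)$ is the geometric genus. This
notion was introduced by Demailly as an algebraic counterpart of Kobayashi
hyperbolicity \cite{Dem97}. It is closely related to Lang's conjecture that, in
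a variety of general type, the positive-dimensional subvarieties that are not of
general type all lie in one proper closed subset \cite{Lan86}.

The basic test case for these questions is a very general hypersurface of degree
$d$ in $\PP^n$. For $d\le 2n-3$ it contains lines, whereas for $d\ge 2n$ it is
algebraically hyperbolic by work of Clemens, which Ein extended to complete
intersections \cite{Cle86,Ein88}. The degrees in between have been treated for
$d=2n-1$ and $n\ge4$ by Voisin \cite{Voi96}, for $d=2n-2$ and $n\ge6$ by
Pacienza and by Clemens and Ran \cite{Pac04,CR04}, for quintic surfaces by
Coskun and Riedl \cite{CR19}, and for octic fourfolds by Yeong \cite{Yeo22}.
This leaves the sextic threefold. It contains no rational or elliptic curves
\cite{Voi96,CR04}, but its algebraic hyperbolicity is left open in \cite{Yeo22},
and to our knowledge has remained so. For complete intersections, Bastianelli
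and Pacienza have characterized algebraic hyperbolicity when the codimension is
at most $(n-3)/2$ \cite{BP26}.

The usual approach generates the normal bundle of a curve of degree $e$ by
copies of $\Omega_{\PP^n}(1)$, each of which lowers the resulting bound for
$2g-2$ by at most $e$. In the remaining cases this runs into two problems:

\begin{enumerate}
\item There may be too many copies whose image has rank $1$. Such a copy
  determines a line through each point of the curve, and one has to understand
  how these lines meet the hypersurfaces that cut out $X$.
\item On a threefold a single copy may generate the whole normal bundle. For the
  sextic this gives only $2g-2\ge0$. The error term is the degree of a scroll of
  planes through the curve. In contrast to the scrolls of lines used in
  \cite{CR19}, such a scroll meets $X$ in a surface, so that B\'ezout's theorem
  does not compare its degree with $e$.
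\end{enumerate}

In this paper we solve both problems, for complete intersections of any
codimension. The central concept is the \emph{support} of a conormal vector. As
a subvariety of $X$ deforms together with $X$, its conormal vectors at a point
$p$ can be viewed as linear functionals on the equations vanishing at $p$. We
say that such a functional is supported on a subscheme if it annihilates the
ideal of this subscheme. Along a curve of degree $e$, the conormal vectors of
slope bigger than $e/2$ turn out to be supported on a line, and a dimension
count bounds their number. If we lower the slope a little they are supported on
a plane, and in fact on a conic in this plane. These conics sweep out a surface,
to which B\'ezout's theorem applies again.

To state the results, let $X\subset\PP^n$ be a very general complete
intersection of dimension $m\ge2$ with $K_X=\calO_X(\kappa)$ and $\kappa\ge1$,
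and let $d$ be the largest degree of its equations. Let $Y$ be a resolution of a
positive-dimensional subvariety of codimension $r$ that is not contained in the
union of the lines of $X$, and denote by $H$ the hyperplane class on $Y$. We
show that
\begin{itemize}
\item $K_Y-\frac1d H$ is pseudo-effective if $r<2\kappa$ (Theorem
  \ref{thm-main}), and
\item $K_Y-\frac1{6d}H$ is pseudo-effective if $r=2\kappa$ and $X$ is a
  hypersurface or a threefold (Theorem \ref{thm-boundary}).
\end{itemize}
It follows that \emph{a very general complete intersection of dimension $m\ge2$
is algebraically hyperbolic if and only if $\kappa\ge\max(1,m-2)$}, and that in
this case all its subvarieties are of general type (Corollary \ref{cor-class}).
For example, every curve on the very general sextic threefold satisfies
$2g(C)-2\ge\frac1{36}\deg C$. We also obtain Lang's conjecture, with the union
of the lines as the exceptional set, for complete intersections with
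$2\kappa\ge m$ and for hypersurfaces with $d\ge 3n/2$ (Corollary
\ref{cor-lang}). For hypersurfaces, Coskun and Riedl had proved algebraic
hyperbolicity outside the lines for $d\ge(3n+2)/2$ by a different method
\cite{CR22}.

The paper is organized as follows. Chapter \ref{sec-prelim} collects what we
need on complete intersections, slopes, and heights. In Chapter
\ref{sec-conormal} we construct the conormal bundles and study the vectors
supported on lines. The construction is the one of Clemens, Ein, and Voisin
\cite{Cle86,Ein88,Voi96}; the multiplication maps that we apply to it go back to
\cite{Cle03,CR04}, and the use of scroll degrees to \cite{CR19}. Chapter
\ref{sec-planes} treats planes and conics and derives the classification. Two
computations for finite supports are given in Appendix \ref{sec-finite}.

\section{Preliminaries} \label{sec-prelim}

\subsection{Very general complete intersections}

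We work over $\CC$, and subvarieties are always closed and integral.

\begin{notation}[Complete intersections] \label{not-ci}
  Let $S=\CC[x_0,\dots,x_n]$, and fix degrees $2\le d_1\le\cdots\le d_c$ with
  $c\ge1$ and $m:=n-c\ge2$. We set
    \[ d:=d_c \qquad\text{and}\qquad \kappa:=d_1+\cdots+d_c-n-1. \]
  For a homogeneous ideal $I$ we write $I_\dd:=I_{d_1}\oplus\cdots\oplus
  I_{d_c}$. Throughout the paper, $F=(F_1,\dots,F_c)\in S_\dd$ will be a tuple
  whose coefficients are algebraically independent over $\Qbar$, and
  $X\subset\PP^n$ its zero locus. This excludes only countably many
  hypersurfaces in $S_\dd$, and is what we mean by $X$ being \emph{very general}
  of type $(d_1,\dots,d_c)$.

  Note that $F$ lies in every non-empty open subset of $S_\dd$ defined over
  $\Qbar$. In particular, all the schemes $X_i:=\{F_1=\cdots=F_i=0\}$ are smooth
  of codimension $i$, and $K_X=\calO_X(\kappa)$. We denote by $L\subset X$ the
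  union of all lines in $X$; it is a closed subset.
\end{notation}

\begin{lemma} \label{lem-count}
  For $X$ as in Notation \ref{not-ci} we have:
  \begin{enumerate}
  \item \label{lem-count:a}
    $X$ contains a line if and only if $\kappa\le m-3$.
  \item \label{lem-count:b}
    The smooth conics in $X$ lie in a closed subset of dimension at most
    $m-2\kappa-2$.
  \item \label{lem-count:c}
    If $m=3$ and $\kappa=1$ then $X$ contains no plane curve of degree at most
    $3$.
  \item \label{lem-count:d}
    If $X$ is a threefold of type $(3,4)$ or $(2,2,4)$ then $X_{c-1}$ contains
    at most finitely many planes, and each of them meets $X$ in a smooth
    quartic.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Lines, smooth conics, and integral plane cubics in $\PP^n$ form families of
  dimensions $2n-2$, $3n-1$, and $3n+3$. They impose $k+1$, $2k+1$, and $3k$
  independent conditions on forms of degree $k\ge2$, respectively. Hence those
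  contained in $X$ form families of dimensions at most $m-3-\kappa$,
  $m-3-2\kappa$, and $-3\kappa$. This shows \ref{lem-count:b},
  \ref{lem-count:c}, and one direction of \ref{lem-count:a}. The existence of
  lines for $m-3-\kappa\ge0$ is \cite[Th\'eor\`eme 2.1]{DM98}.

  In \ref{lem-count:d}, the same count for planes in $X_{c-1}$ gives the
  dimensions $9-10$ and $12-12$. The quartic $F_c$ is then general with respect
  to these planes.
\end{proof}

\subsection{Slopes and heights}

In this section $C$ denotes a smooth connected projective curve with function
field $K$. For a vector bundle $E$ on $C$ we write $E_K$ for its generic fiber.
Subspaces of $E_K$ correspond to subbundles of $E$ by saturation.

\begin{remark}[Slopes] \label{rem-slopes}
  We denote by $\mu_{\max}(E)$ the largest slope of a non-zero subbundle of $E$,
  and by $\mu_{\min}(E)$ the smallest slope of a non-zero quotient bundle. The
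  following facts are standard.
  \begin{enumerate}
  \item \label{rem-slopes:a}
    If $E$ embeds into a direct sum of copies of $E'$ then
    $\mu_{\max}(E)\le\mu_{\max}(E')$. If a direct sum of copies of $E$ maps
    generically onto $E'$ then $\mu_{\min}(E')\ge\mu_{\min}(E)$.
  \item \label{rem-slopes:b}
    A globally generated coherent sheaf has non-negative degree. So if $E$ is
    globally generated, all its subsheaves have degree at most $\deg E$, and
    $\mu_{\max}(E)\le\deg E$.
  \item \label{rem-slopes:c}
    For every real number $a$ the Harder--Narasimhan filtration gives a
    subbundle $E^{>a}\subset E$ with $\mu_{\min}(E^{>a})>a$ and
    $\mu_{\max}(E/E^{>a})\le a$, where a condition on a zero bundle is void.
  \end{enumerate}
\end{remark}

\begin{notation}[Heights] \label{not-height}
  Let $M_k$ be the kernel of the evaluation map $S_k\otimes\calO_{\PP^n}\to
  \calO_{\PP^n}(k)$. Fix a non-constant morphism $p:C\to X$ of degree $e:=\deg
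  p^*\calO(1)$. For $k\ge1$ the bundle
    \[ E_k:=p^*M_k^\vee \]
  is then globally generated of degree $ke$.

  We also regard $p$ as a $K$-point of $\PP^n$, with ideal $I_p\subset S\otimes
  K$. The generic fiber of $E_k$ is dual to $(I_p)_k$. For a subspace $U\subset
  S_k\otimes K$ we define the \emph{height} $h(U)\ge0$ to be minus the degree of
  the corresponding subbundle of $S_k\otimes\calO_C$. If $U\subset(I_p)_k$, its
  annihilator is a subbundle $U^\perp\subset E_k$ with
    \[ \deg U^\perp = ke-h(U). \tag{1} \]

  For a linear subspace $\Lambda\subset\PP^n_K$ we set
  $h(\Lambda):=h((I_\Lambda)_1)$, so that $h(p)=e$. The linear forms on
  $\Lambda$ form a quotient bundle $\calR_\Lambda$ of $S_1\otimes\calO_C$ of
  degree $h(\Lambda)$. Those vanishing on a linear subspace
  $\Lambda'\subset\Lambda$ form a subbundle of degree $h(\Lambda)-h(\Lambda')$.
  Moreover,
    \[ h((I_\Lambda)_2) = \deg\Sym^2\calR_\Lambda
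       = (\dim\Lambda+2)\,h(\Lambda). \tag{2} \]
\end{notation}

The next lemma is a form of B\'ezout's theorem. Its first part is the scroll
estimate of \cite{CR19}.

\begin{lemma} \label{lem-bezout}
  Let $p:C\to X$ be as in Notation \ref{not-height}.
  \begin{enumerate}
  \item \label{lem-bezout:a}
    Assume that $p(C)\not\subset L$, and let $\ell\subset\PP^n_K$ be a line
    through $p$. Then $h(\ell)\ge e/d$. If every $F_i|_\ell$ vanishes to order
    at least $d_i$ at $p$ then $h(\ell)\ge e$.
  \item \label{lem-bezout:b}
    Assume that a general point of $p(C)$ lies on no plane curve of degree at
    most $\delta$ in $X$. Let $\Lambda\subset\PP^n_K$ be a plane through $p$,
    and let $Q\subset\Sym^\delta\calR_\Lambda$ be an invertible subsheaf
    consisting of forms that vanish at $p$. Then
      \[ e \le d\cdot\big(\delta\,h(\Lambda)-\deg Q\big). \]
  \end{enumerate}
\end{lemma}

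\begin{proof}
  For a linear space $\Lambda$ through $p$, let $\Sigma\subset C\times\PP^n$ be
  its closure and $\xi$ the pull-back of the hyperplane class. Then $\xi$ is nef
  with $\xi^{\dim\Sigma}=h(\Lambda)$, and $p$ defines a section
  $\sigma\subset\Sigma$ with $\xi\cdot\sigma=e$.

  \ref{lem-bezout:a} By assumption some $F_i$ does not vanish on $\ell$. It
  defines an effective divisor of class $d_i\xi$ on the surface $\Sigma$ that
  contains $\sigma$ with some multiplicity $a\ge1$. Intersecting with $\xi$
  gives $ae\le d_i\,h(\ell)$, which implies both statements.

  \ref{lem-bezout:b} The sheaf $Q$ defines an effective divisor $D$ on the
  threefold $\Sigma$ with $\xi^2\cdot D=\delta\,h(\Lambda)-\deg Q$. Let $D'$ be
  an irreducible component of $D$ containing $\sigma$. Its general fiber over
  $C$ is a plane curve of degree at most $\delta$, so some $F_i$ does not vanish
  on $D'$. As $F_i$ vanishes on $\sigma$, we get $e\le d_i\,\xi^2\cdot D'\le
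  d\,\xi^2\cdot D$.
\end{proof}

\section{Conormal vectors supported on lines} \label{sec-conormal}

From now on we assume that $\kappa\ge1$, except in Corollary \ref{cor-class}.
Let $\calX\subset\PP^n\times S_\dd$ be the universal zero locus. It is the total
space of the bundle $M:=M_{d_1}\oplus\cdots\oplus M_{d_c}$ on $\PP^n$, whose
fiber at a point $p$ is $(I_p)_\dd$. The group $G=\GL_{n+1}$ acts on $\calX$,
and we write $G_p$ for the stabilizer of $p$. A subvariety of $X$ will give us a
$G$-invariant subvariety of $\calX$, and hence a $G_p$-invariant subvariety of
$(I_p)_\dd$. We start by studying the conormal spaces of the latter.

\begin{definition}[Support] \label{def-support}
  Let $p$ be a rational point of $\PP^n$ over a field containing $\CC$. A linear
  functional $\phi=(\phi_1,\dots,\phi_c)$ on $(I_p)_\dd$ is said to be
  \emph{supported} on a closed subscheme $Z$ through $p$ if it vanishes on
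  $(I_Z)_\dd$. For a space $V$ of such functionals we denote by $V_Z\subset V$
  the subspace of those supported on $Z$.
\end{definition}

For hypersurfaces, Voisin has shown that a line supporting a large conormal
space has high contact with $X$ \cite{Voi96}. In the following version, only
part of the conormal space has to be supported on the line.

\begin{lemma} \label{lem-lines}
  Let $p\in\PP^n(\CC)$, and let $A\subset(I_p)_\dd$ be a $G_p$-invariant
  subvariety of codimension $r\le2\kappa$. Let $P=(P_1,\dots,P_c)$ be a general
  point of $A$, with conormal space $V=(T_PA)^\perp$. If $\ell$ is a line
  through $p$ with $\dim V_\ell>\kappa$, then every $P_i|_\ell$ vanishes to
  order at least $d_i$ at $p$.
\end{lemma}

\begin{proof}
  We may assume that such a line exists for general $P$. It is then unique: for
  two different lines through $p$ we have $I_\ell+I_{\ell'}=I_p$, hence
  $V_\ell\cap V_{\ell'}=0$, whereas $\dim V\le2\kappa$. So after replacing $A$
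  by a smooth invariant open subset, the line defines an equivariant morphism
  from $A$ to the space $\PP^{n-1}$ of lines through $p$, and the number
  $t:=\dim V_\ell>\kappa$ is constant.

  Fix a line $\ell$, and let $A_\ell\subset A$ be the fiber over it. As $G_p$
  acts transitively on $\PP^{n-1}$ with connected stabilizer, $A_\ell$ is smooth
  and irreducible of codimension $n-1$ in $A$, and it suffices to consider a
  general point $P\in A_\ell$. Choose coordinates $x,y,z_1,\dots,z_{n-1}$ with
  $\ell=\{z=0\}$ and $p=\{x=z=0\}$, and let $\mathfrak u$ be the span of the
  $n-1$ vector fields $x\,\partial/\partial z_j$. Then
    \[ T_PA = T_PA_\ell+\mathfrak u\cdot P. \]

  Let $\pi:(I_p)_\dd\to N:=\bigoplus_i x\cdot\CC[x,y]_{d_i-1}$ be the
  restriction to $\ell$, so that $\dim N=\kappa+n+1$. Denote by $s$ the
  dimension of the closure of $\pi(A_\ell)$, and by $T\subset N$ its tangent
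  space at $\pi(P)$. By generic smoothness, the fiber of $\pi|_{A_\ell}$ through
  $P$ has codimension
    \[ r+(n-1)+s-\dim N = r+s-\kappa-2 \tag{3} \]
  at $P$ in the affine space $P+(I_\ell)_\dd$, and $\pi(T_{P'}A_\ell)=T$ for all
  points $P'$ of this fiber near $P$. For these points the linear map
    \[ \nu(P'):\mathfrak u\to N/T, \quad u\mapsto\pi(u\cdot P') \]
  therefore has cokernel $N/\pi(T_{P'}A)$, which is of dimension $t$. Its kernel
  thus has dimension
    \[ j = (n-1)-(\dim N-s-t) = s+t-\kappa-2. \]

  Now the same formula defines an affine map
  $\nu:P+(I_\ell)_\dd\to\Hom(\mathfrak u,N/T)$. It is surjective, since adding
  $\sum_k z_kR_k(x,y)$ to $P$ changes the image of $x\,\partial/\partial z_k$ by
  $xR_k$. The linear maps with $j$-dimensional kernel and $t$-dimensional
  cokernel have codimension $jt$. Comparing with $(3)$ we obtain
  $jt\le r+s-\kappa-2=r-t+j$, and hence
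    \[ j\,(t-1) \le r-t \le \kappa-1 < t-1. \]
  This means that $j=0$, and so $s=\kappa+2-t\le1$.

  Finally, $A_\ell$ is invariant under scalar matrices and under the flow of
  $x\,\partial/\partial y$. Hence $T$ contains both $(d_i\,P_i|_\ell)_i$ and
  $(x\,\partial_yP_i|_\ell)_i$. Unless $P|_\ell=0$, there is thus an $a\in\CC$
  with $x\,\partial_yP_i|_\ell=a\,d_i\,P_i|_\ell$ for all $i$. As
  $x\,\partial_y$ is nilpotent we must have $a=0$. So in any case each
  $P_i|_\ell$ is a multiple of $x^{d_i}$.
\end{proof}

\begin{construction}[The conormal bundle $V$] \label{con-conormal}
  Let $f:Y\to X$ be a projective resolution of a positive-dimensional subvariety
  of codimension $r\le2\kappa$ that is not contained in $L$. We write $H$ for
  the class of $f^*\calO(1)$.

  First we let $Y$ vary with $X$. The data $(F,Y,f)$ are defined over a finitely
  generated extension of $\Qbar$. Spreading them out, we obtain a smooth variety
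  $T_0$ over $\Qbar$, a morphism $T_0\to S_\dd$, a smooth projective family
  $\calY_0\to T_0$ with connected fibers, and a morphism $\calY_0\to\calX$ over
  $S_\dd$. Our data are the fiber at a complex point $t_0$ lying over the
  generic point of $T_0$. As $F$ is very general the map $T_0\to S_\dd$ is
  dominant, so we may assume that it is smooth. We set $T=G\times T_0$ and
  $\calY=G\times\calY_0$, and extend the above maps to equivariant morphisms
    \[ T\to S_\dd \qquad\text{and}\qquad \Phi:\calY\to\calX. \]
  Then $Y$ is the fiber of $\calY$ over $t=(1,t_0)$.

  Let $N_f$ and $N$ be the cokernels of $T_Y\to f^*T_X$ and $T_\calY|_Y\to
  f^*T_\calX$, respectively. The snake lemma gives an exact sequence
    \[ \ker(T_tT\to S_\dd)\otimes\calO_Y \to N_f \to N \to 0. \tag{4} \]
  By equivariance $\calY\to\PP^n$ is smooth. As $M$ is the relative tangent
  bundle of $\calX\to\PP^n$, the natural map $f^*M\to N$ is therefore
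  surjective.

  The closure $\calA$ of $\Phi(\calY)$ is $G$-invariant. As $G_p$ is connected,
  its fiber over a point $p\in\PP^n$ is a $G_p$-invariant subvariety
  $A_p\subset(I_p)_\dd$, of codimension at most $r$. There is a dense
  $G$-invariant open subset of $\calY$, defined over $\Qbar$, that maps
  submersively to smooth points of $\calA$ at which Lemma \ref{lem-lines} holds.
  By the choice of $t_0$ it meets $Y$ in a non-empty open subset $Y^\circ$. At a
  point $y\in Y^\circ$ with image $p$, the fiber of $N$ is $(I_p)_\dd/T_FA_p$.
  We shrink $Y^\circ$ so that $f$ is an immersion on it and $f(Y^\circ)\cap
  L=\emptyset$, and allow ourselves to shrink it further when necessary.

  A \emph{test curve} is a non-constant morphism $\gamma:C\to Y$ from a smooth
  connected projective curve whose image meets $Y^\circ$. We apply Notation
  \ref{not-height} to $p=f\circ\gamma$, and call the subbundle
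    \[ V:=(\gamma^*N)^\vee \subset E_{d_1}\oplus\cdots\oplus E_{d_c} \]
  the \emph{conormal bundle} of the test curve. Its rank is at most $r$. For a
  subscheme $Z\subset\PP^n_K$ through $p$ we write $V_Z$ also for the subbundle
  with generic fiber $(V_K)_Z$.
\end{construction}

\begin{lemma} \label{lem-conormal}
  The conormal bundle $V$ of a test curve has the following properties.
  \begin{enumerate}
  \item \label{lem-conormal:a}
    $\deg\gamma^*K_Y\ge\kappa e-\deg V$.
  \item \label{lem-conormal:b}
    We have $\phi(x\cdot\partial_uF)=0$ for all $\phi\in V_K$, $x\in(I_p)_1$,
    and $u\in K^{n+1}$, where $\partial_u$ is the directional derivative.
  \item \label{lem-conormal:c}
    If $\ell\subset\PP^n_K$ is a line through $p$ with $h(\ell)<e$ then
    $\rk V_\ell\le\kappa$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  \ref{lem-conormal:a} The map $\gamma^*T_Y\to p^*T_X$ is generically injective,
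  hence injective, and so $\deg\gamma^*N_f=\deg\gamma^*K_Y-\kappa e$. By $(4)$
  the kernel of $\gamma^*N_f\to\gamma^*N$ is globally generated. Hence
  $\deg\gamma^*N_f\ge\deg\gamma^*N\ge-\deg V$, where the last difference is the
  length of the torsion of $\gamma^*N$.

  \ref{lem-conormal:b} This can be checked at a general closed point of $C$.
  There $x\,\partial_u$ lies in the Lie algebra of $G_p$, so that
  $x\cdot\partial_uF$ is tangent to $A_p$.

  \ref{lem-conormal:c} If $\rk V_\ell>\kappa$ then Lemma \ref{lem-lines},
  applied at general closed points of $C$, shows that every $F_i|_\ell$ vanishes
  to order at least $d_i$ at $p$. By Lemma \ref{lem-bezout} \ref{lem-bezout:a}
  this implies $h(\ell)\ge e$.
\end{proof}

\begin{remark}[From test curves to $K_Y$] \label{rem-psef}
  By \cite[Theorem 0.2]{BDPP13}, a line bundle on a smooth projective variety is
  pseudo-effective if it has non-negative degree on the general member of every
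  covering family of curves. The normalization of such a member is a test curve.
  So if $\epsilon>0$ is a rational number with
    \[ \deg V\le(\kappa-\epsilon)\,e \]
  for all test curves, then $K_Y-\epsilon H$ is pseudo-effective by Lemma
  \ref{lem-conormal} \ref{lem-conormal:a}. As $H$ is big, $Y$ is then of general
  type. If $Y$ is a curve, the statement just says that
  $2g(Y)-2\ge\epsilon\deg H$.
\end{remark}

Our task is therefore to bound the degree of $V$. The following construction
shows that subbundles of large slope have small support.

\begin{construction}[Contractions] \label{con-contract}
  Let $V'\subset V$ be a non-zero subbundle, and let $k\in\{1,2\}$.
  Multiplication with a tuple in $\bigoplus_iS_{d_i-k}$ defines a morphism
  $M_k\to M$, and dually a morphism $V'\to E_k$. We denote by $W_k(V')\subset
  E_k$ the saturation of the sum of the images of all these morphisms. Its
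  annihilator in $(I_p)_k$ consists of all forms $q$ such that $V'_K$ vanishes
  on $(q)_\dd$. In particular, the annihilator of $W_1(V')$ cuts out the
  smallest linear space through $p$ on which $V'$ is supported, and the
  dimension of this space is $\rk W_1(V')$.

  As $(I_p)_k$ generates $I_p$ in all degrees $d_i\ge2$, the bundle $V'$ embeds
  into a direct sum of copies of $W_k(V')$. By Remark \ref{rem-slopes} we
  conclude that
    \[ \mu_{\max}(V')\le\mu_{\max}(W_k(V')), \qquad
       \mu_{\min}(V')\le\mu_{\min}(W_k(V')), \tag{5} \]
  and consequently
    \[ \rk W_k(V')\cdot\mu_{\min}(V') \le \deg W_k(V') \le ke. \tag{6} \]
\end{construction}

\begin{lemma} \label{lem-split}
  For every line $\ell\subset\PP^n_K$ through $p$ we have
    \[ \deg V_\ell\le\rk V_\ell\cdot(e-h(\ell)) \qquad\text{and}\qquad
       \deg(V/V_\ell)\le\rk(V/V_\ell)\cdot h(\ell). \]
\end{lemma}

\begin{proof}
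  By $(1)$ the line bundle $W=(I_\ell)_1^\perp\subset E_1$ has degree
  $e-h(\ell)$. The contractions embed $V$ into a direct sum of copies of $E_1$,
  and $V_\ell$ is the inverse image of the corresponding sum of copies of $W$.
  This gives the first inequality. It also shows that $V/V_\ell$ embeds into a
  sum of copies of $E_1/W$, which is globally generated of degree $h(\ell)$. So
  the second inequality follows from Remark \ref{rem-slopes}.
\end{proof}

\begin{theorem} \label{thm-main}
  Let $Y$ be a resolution of a positive-dimensional subvariety of $X$ that is
  not contained in $L$ and has codimension $r<2\kappa$. Then $K_Y-\frac1dH$ is
  pseudo-effective.
\end{theorem}

\begin{proof}
  By Remark \ref{rem-psef} we have to show that $\deg V\le(\kappa-\frac1d)\,e$
  for every test curve. Let $V'=V^{>e/2}$. If $V'=0$ then $\deg
  V\le(\kappa-\frac12)\,e$, and we are done since $d\ge2$.

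  Otherwise $(6)$ shows that $W_1(V')$ has rank $1$ and degree bigger than
  $e/2$. So $V'$ is supported on a line $\ell$, whose height $h$ is less than
  $e/2$ by $(1)$. Hence $t:=\rk V_\ell\le\kappa$ by Lemma \ref{lem-conormal}
  \ref{lem-conormal:c}. As $0\le h\le e-h$, Lemma \ref{lem-split} gives
    \[ \deg V \le t\,(e-h)+(2\kappa-1-t)\,h
       \le \kappa\,(e-h)+(\kappa-1)\,h = \kappa e-h. \]
  But $h\ge e/d$ by Lemma \ref{lem-bezout} \ref{lem-bezout:a}.
\end{proof}

\section{Conormal vectors supported on planes} \label{sec-planes}

For curves in a threefold with $\kappa=1$ we have $r=2\kappa$, and the above
argument only shows that $\deg V\le\kappa e$. In this section we gain the
missing multiple of $e$ by using the contractions in degree $2$ as well. The two
lemmas of Appendix \ref{sec-finite} will rule out the degenerate cases in which
the support is finite.

\begin{theorem} \label{thm-boundary}
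  Assume that $X$ is a hypersurface or a threefold. Let $Y$ be a resolution of a
  positive-dimensional subvariety of $X$ that is not contained in $L$ and has
  codimension $r=2\kappa$. Then $K_Y-\frac1{6d}H$ is pseudo-effective.
\end{theorem}

\begin{proof}
  We start by shrinking $Y^\circ$. As $\dim Y=m-2\kappa$, we may assume by Lemma
  \ref{lem-count} \ref{lem-count:b} that $f(Y^\circ)$ meets no line or conic of
  $X$. If $X$ is not a hypersurface then $m=3$, so that $\kappa=1$ and $Y$ is a
  curve. In this case $\sum_i(d_i-1)=5$, and the type of $X$ is one of
    \[ (2,5),\quad(3,4),\quad(2,2,4),\quad(2,3,3),\quad(2,2,2,3),\quad
       (2,2,2,2,2). \tag{7} \]
  If $f(Y)$ lies in one of the planes of Lemma \ref{lem-count} \ref{lem-count:d}
  then it is a smooth plane quartic, so $K_Y=H$ and there is nothing to show.
  Hence we may assume that $f(Y^\circ)$ avoids these planes.

  Now fix a test curve, and set
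    \[ \epsilon=\tfrac1{6d}\le\tfrac1{12}, \qquad
       \theta=\tfrac12-\epsilon\ge\tfrac5{12}, \qquad V'=V^{>\theta e}. \]
  We have to show that $\deg V\le(\kappa-\epsilon)\,e$. This is clear if $V'=0$,
  as then $\deg V\le2\kappa\theta e$. Otherwise $W_1(V')$ has rank $1$ or $2$ by
  $(6)$.

  \smallskip
  \emph{Case 1: $\rk W_1(V')=1$.} Then $V'$ is supported on a line $\ell$ of
  height $h<e$, and $\rk V_\ell\le\kappa$ by Lemma \ref{lem-conormal}
  \ref{lem-conormal:c}. Let $V''\subset V'$ be the maximal destabilizing
  subbundle, which is semistable of slope $\mu=\mu_{\max}(V)>0$. The bundle
  $W_2(V'')$ is contained in the rank-$2$ bundle $(I_\ell)_2^\perp$. If its rank
  were $1$, its annihilator would be the degree-$2$ part of the ideal of a
  subscheme of $\ell$ of length $2$ through $p$. Then $V''$ would be supported
  on this subscheme, in contradiction to Lemma \ref{lem-two}. Hence
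  $W_2(V'')=(I_\ell)_2^\perp$, and $(1)$, $(2)$, and $(6)$ give
    \[ 2\mu\le2e-3h. \]
  We claim that $\deg V\le\kappa\,(\mu+h)$. If $\mu\le h$ this follows from
  $\deg V\le2\kappa\mu$. If $\mu>h$ it follows from $\deg V_\ell\le\mu\cdot\rk
  V_\ell$, the second inequality of Lemma \ref{lem-split}, and $\rk
  V_\ell\le\kappa$. By Lemma \ref{lem-bezout} \ref{lem-bezout:a} we conclude
  that
    \[ \deg V\le\kappa\,\big(e-\tfrac h2\big)
       \le\big(\kappa-\tfrac1{2d}\big)\,e. \]

  \smallskip
  \emph{Case 2: $\rk W_1(V')=2$ and $\rk V'=1$.} Here $\deg V'\le e/2$ by $(6)$,
  and so
    \[ \deg V\le\tfrac e2+(2\kappa-1)\,\theta e\le(\kappa-\epsilon)\,e. \]

  \smallskip
  \emph{Case 3: $\rk W_1(V')=2$ and $\rk V'\ge2$.} We will show that this case
  does not occur. The bundle $V'$ is supported on a plane $\Lambda$, but not on
  a line. By $(1)$ and $(6)$ the height $h$ of this plane satisfies
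    \[ h=e-\deg W_1(V')<e-2\theta e=2\epsilon e. \]

  Assume for a moment that $X$ is one of the threefolds in $(7)$. If an equation
  $F_i$ of degree $d_i\le3$ did not vanish on $\Lambda$, then by Lemma
  \ref{lem-count} \ref{lem-count:c} we could apply Lemma \ref{lem-bezout}
  \ref{lem-bezout:b} to the trivial subsheaf generated by $F_i$. This would give
  the contradiction $e\le3dh<6d\epsilon e=e$. So all equations of degree at most
  $3$ vanish on $\Lambda$. This excludes the last three types in $(7)$ because
  $X$ contains no plane, and the types $(3,4)$ and $(2,2,4)$ by our choice of
  $Y^\circ$. Hence in any case
    \[ \text{$X$ is a hypersurface, or $X$ is a threefold of type $(2,5)$ with
       $F_1|_\Lambda=0$.} \tag{8} \]

  Next we consider $W_2(V')$, which lies in the rank-$5$ bundle
  $(I_\Lambda)_2^\perp$. As $5\theta>2$, its rank $w$ is at most $4$ by $(6)$.
  Its annihilator modulo $(I_\Lambda)_2$ is thus a non-zero subbundle
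  $Q\subset\Sym^2\calR_\Lambda$ of conics through $p$. By $(1)$, $(2)$, and
  $(6)$ we have
    \[ \rk Q=5-w \qquad\text{and}\qquad
       -\deg Q=2e-\deg W_2(V')-4h<(2-w\theta)\,e-4h. \tag{9} \]
  If $w=4$ then Lemma \ref{lem-bezout} \ref{lem-bezout:b} gives the
  contradiction
    \[ e\le d\,(2h-\deg Q)<4d\epsilon e<e. \]
  So $\rk Q\ge2$. If $Q_K$ contained two coprime conics then $V'$ would be
  supported on their intersection. By $(8)$ and Lemma \ref{lem-four} this is
  impossible, since $\rk V'\ge2$. As $K$ is infinite, it follows that all conics
  in $Q_K$ have a common linear factor $\lambda$. We write $Q_K=\lambda\cdot U$
  for a space $U$ of linear forms on $\Lambda$, and let $\ell\subset\Lambda$ be
  the line defined by $\lambda$.

  If $\dim U=3$ then $\ell$ passes through $p$, and $W_2(V')$ annihilates
  $(I_\ell)_2$. But then $V'$ is supported on $\ell$, which we have excluded. So
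  $\dim U=2$ and $w=3$, and $U$ is the space of linear forms vanishing at a
  point $q\in\Lambda(K)$. The subbundles of $\calR_\Lambda$ given by $\lambda$
  and $U$ have degrees $h-h(\ell)$ and $h-h(q)$. Multiplication embeds their
  tensor product fiberwise into $\Sym^2\calR_\Lambda$, so this tensor product is
  $Q$. Hence $(9)$ yields
    \[ 2h(\ell)+h(q)=3h-\deg Q<(2-3\theta)\,e\le\tfrac34\,e. \tag{10} \]
  As the conics in $Q_K$ pass through $p$, we have $q=p$ or $p\in\ell$. In the
  first case $h(q)=e$. In the second case $W_1(V')$ has the quotient line bundle
  $W_1(V')/(I_\ell)_1^\perp$ of degree $h(\ell)-h$, so that
  $2h(\ell)>2\theta e\ge\frac56\,e$ by $(5)$. Both cases contradict $(10)$.
\end{proof}

From Theorems \ref{thm-main} and \ref{thm-boundary} we now obtain our two
applications.

\begin{corollary}[Lang's conjecture] \label{cor-lang}
  Let $X\subset\PP^n$ be a very general complete intersection of dimension
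  $m\ge2$ with $K_X=\calO_X(\kappa)$ and $\kappa\ge1$. Assume that $2\kappa\ge
  m$, or that $m=3$, or that $X$ is a hypersurface of degree $d\ge3n/2$. Then
  the union of all positive-dimensional subvarieties of $X$ that are not of
  general type is the proper closed subset $L$. Moreover,
    \[ 2g(C)-2\ge\tfrac1{6d}\deg C \]
  for every integral curve $C\subset X$ that is not contained in $L$.
\end{corollary}

\begin{proof}
  Every positive-dimensional subvariety has codimension at most $m-1$. This
  number is less than $2\kappa$ in the first case, and at most $2\kappa$ in the
  other two. So by Theorems \ref{thm-main} and \ref{thm-boundary} and Remark
  \ref{rem-psef}, the subvarieties not contained in $L$ are of general type, and
  the curves among them satisfy the inequality. Finally, lines are not of
  general type, and $L\ne X$ as $K_X$ is ample.
\end{proof}

\begin{corollary}[Classification] \label{cor-class}
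  For a very general complete intersection $X\subset\PP^n$ of dimension $m\ge2$
  with $K_X=\calO_X(\kappa)$, the following statements are equivalent:
  \begin{enumerate}
  \item \label{cor-class:a} $X$ is algebraically hyperbolic.
  \item \label{cor-class:b} Every positive-dimensional subvariety of $X$ is of
    general type.
  \item \label{cor-class:c} $X$ is of general type and contains no line.
  \item \label{cor-class:d} $\kappa\ge\max(1,m-2)$.
  \end{enumerate}
\end{corollary}

\begin{proof}
  Statements \ref{cor-class:c} and \ref{cor-class:d} are equivalent by Lemma
  \ref{lem-count} \ref{lem-count:a}. If they hold then $L=\emptyset$, and we
  have $2\kappa\ge m$ unless $m=3$. So Corollary \ref{cor-lang} gives
  \ref{cor-class:a} and \ref{cor-class:b}.

  If \ref{cor-class:d} fails then either $X$ contains a line, or $m=2$ and
  $\kappa=0$. In the latter case $X$ is a projective K3 surface, and thus
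  contains a rational curve by the theorem of Bogomolov and Mumford
  \cite[Appendix]{MM83}. Hence \ref{cor-class:a} and \ref{cor-class:b} fail as
  well.
\end{proof}

\begin{example}[Hypersurfaces]
  By Corollary \ref{cor-class}, a very general hypersurface of degree $d$ in
  $\PP^n$ with $n\ge3$ is algebraically hyperbolic if and only if
  $d\ge\max(5,2n-2)$. For the sextic threefold, Theorem \ref{thm-boundary} gives
    \[ 2g(C)-2\ge\tfrac1{36}\deg C \]
  for all integral curves $C$. In all other cases Theorem \ref{thm-main} applies
  and gives the constant $\frac1d$, which for the quintic surface is the bound
  of \cite{CR19}.
\end{example}

Our results do not cover the codimension $r=2\kappa$ for arbitrary complete
intersections, nor any larger codimension. By Lemma \ref{lem-count}
\ref{lem-count:b}, conics can enter the exceptional set only in codimension
$2\kappa+2$ or more. We therefore expect the following.

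\begin{conjecture}
  Let $X$ be a very general complete intersection with $\kappa\ge1$. Then every
  positive-dimensional subvariety of codimension at most $2\kappa+1$ that is not
  contained in $L$ is of general type.
\end{conjecture}

\appendix

\section{Conormal vectors with finite support} \label{sec-finite}

In the proof of Theorem \ref{thm-boundary} we needed that few conormal vectors
are supported on subschemes of length $2$ or $4$. Both statements come from the
relations of Lemma \ref{lem-conormal} \ref{lem-conormal:b} together with
smoothness. Throughout this appendix $V$ is the conormal bundle of a test curve
as in Construction \ref{con-conormal}, and all subschemes are defined over $K$.

\begin{lemma}[Length $2$] \label{lem-two}
  A non-zero subbundle $V'\subset V$ with $\mu_{\min}(V')>0$ is not supported on
  a subscheme $Z$ of length $2$ through $p$.
\end{lemma}

\begin{proof}
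  Assume the contrary, and let $\ell$ be the line spanned by $Z$. Choose
  $x\in(I_p)_1$ with $x|_\ell\ne0$. Then $Z$ is cut out on $\ell$ by $x\lambda$
  for a linear form $\lambda$. Let $q$ be a vector representing the zero of
  $\lambda$ on $\ell$, which may be the point $p$. A non-zero element $\phi\in
  V'_K$ then has the form
    \[ \phi(P_1,\dots,P_c)=\sum_{i=1}^c a_i\cdot\frac{P_i|_\ell}{x}(q) \]
  with $a_1,\dots,a_c\in K$. Let $i$ be the largest index with $a_i\ne0$.

  For $j\le i$ and $R\in S_{d_i-d_j}$, the form $RF_j$ is a global section of
  $p^*M_{d_i}$. It defines a morphism $V'\to\calO_C$, which is zero since
  $\mu_{\min}(V')>0$. Choosing $R$ with $R(q)\ne0$, we see that $F_j|_\ell/x$,
  and hence also $F_j$, vanishes at $q$. So $q$ lies on $X_i$. On the other
  hand, Lemma \ref{lem-conormal} \ref{lem-conormal:b} says that
  $\sum_{j\le i}a_j\,\partial_uF_j(q)=0$ for all $u$. This contradicts the fact
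  that $X_i$ is smooth of codimension $i$.
\end{proof}

\begin{lemma}[Length $4$] \label{lem-four}
  Let $\Lambda$ be a plane through $p$. Assume that $X$ is a hypersurface, or
  that $X$ is a threefold of type $(2,5)$ with $F_1|_\Lambda=0$. If
  $Z\subset\Lambda$ is cut out by two coprime conics $q_1,q_2$ through $p$, then
  $\rk V_Z\le1$.
\end{lemma}

\begin{proof}
  Choose coordinates $x,y,z$ on $\Lambda$ such that $p=\{x=y=0\}$ and $z$ has no
  zero on $Z$. Setting $z=1$ identifies the forms on $\Lambda$ of any degree
  $k\ge2$, modulo $(q_1,q_2)$, with the $4$-dimensional coordinate ring $O$ of
  $Z$. The forms vanishing at $p$ correspond to the $3$-dimensional ideal
  $B=(x,y)\subset O$. It contains the $2$-dimensional subspace $U=Kx+Ky$.

  The Jacobian matrix of $F$ has rank $c$ at every geometric point of $\Lambda$.
  On $X$ this holds by smoothness. At any other point of $\Lambda\subset
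  X_{c-1}$, the first $c-1$ rows are independent, and by Euler's relation the
  column span contains $(0,\dots,0,d\,F_c)\ne0$. As $K$ is infinite, we can
  therefore choose a basis of $K^{n+1}$ such that the first $c$ columns of the
  Jacobian matrix $J$, taken with entries in $O$, form an invertible matrix
  $J_0$.

  An element $\phi\in(V_K)_Z$ is a functional on $B^{\oplus c}$. By Lemma
  \ref{lem-conormal} \ref{lem-conormal:b} it vanishes on $U\cdot Ju$ for all
  $u\in K^{n+1}$. In particular, $\phi\circ J_0$ vanishes on $U^{\oplus c}$,
  which has codimension $c$ in $B^{\oplus c}$. Hence $\rk V_Z\le c$, and we are
  done if $c=1$.

  So let $X$ be of type $(2,5)$ in $\PP^5$, and assume that $\rk V_Z=2$. Then
  every functional vanishing on $U^{\oplus2}$ has the form $\phi\circ J_0$. This
  means that every entry $w$ of $J_0^{-1}J$ satisfies $wU\subset U$. If $w$ acts
  on $B/U$ as the scalar $a\in K$, then $(w-a)B$ is an ideal of $O$ contained in
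  $U$.

  We claim that such an ideal is zero. Indeed, for a non-zero element $\lambda$
  of it there would be $\lambda',\lambda''\in U$ such that the conics
  $x\lambda-z\lambda'$ and $y\lambda-z\lambda''$ lie in $Kq_1+Kq_2$. They are
  independent modulo $z$, so they span this space. But then the point
  $\{\lambda=z=0\}$ lies on $Z$, contrary to the choice of $z$.

  Hence $J_0^{-1}J$ is congruent to a $2\times6$ matrix over $K$ modulo the
  annihilator of $B$. For every $u$ in the $4$-dimensional kernel of this
  matrix, the entries of $Ju$ annihilate $B$. In particular, the linear form
  $\lambda=\partial_uF_1|_\Lambda$ satisfies $x\lambda,y\lambda\in Kq_1+Kq_2$,
  which forces $\lambda=0$ because $q_1$ and $q_2$ are coprime. As the quadric
  $F_1$ is smooth, the map $u\mapsto\partial_uF_1$ is injective. We have thus
  found four independent linear forms vanishing on a plane in $\PP^5$, which is
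  a contradiction.
\end{proof}

\begin{thebibliography}{BDPP13}

\bibitem[BDPP13]{BDPP13}
S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, and T.~Peternell, \emph{The
pseudo-effective cone of a compact K\"ahler manifold and varieties of negative
Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem[BP26]{BP26}
F.~Bastianelli and G.~Pacienza, \emph{Subvarieties of complete intersections of
large degree}, preprint, 2026.

\bibitem[Cle86]{Cle86}
H.~Clemens, \emph{Curves on generic hypersurfaces}, Ann. Sci. \'Ecole Norm. Sup.
(4) \textbf{19} (1986), 629--636.

\bibitem[Cle03]{Cle03}
H.~Clemens, \emph{Lower bounds on genera of subvarieties of generic
hypersurfaces}, Comm. Algebra \textbf{31} (2003), 3673--3711.

\bibitem[CR04]{CR04}
H.~Clemens and Z.~Ran, \emph{Twisted genus bounds for subvarieties of generic
hypersurfaces}, Amer. J. Math. \textbf{126} (2004), 89--120.

\bibitem[CR19]{CR19}
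I.~Coskun and E.~Riedl, \emph{Algebraic hyperbolicity of the very general
quintic surface in $\PP^3$}, Adv. Math. \textbf{350} (2019), 1314--1323.

\bibitem[CR22]{CR22}
I.~Coskun and E.~Riedl, \emph{Clustered families and applications to Lang-type
conjectures}, Proc. Lond. Math. Soc. (3) \textbf{125} (2022), 1353--1376.

\bibitem[Dem97]{Dem97}
J.-P.~Demailly, \emph{Algebraic criteria for Kobayashi hyperbolic projective
varieties and jet differentials}, Algebraic geometry (Santa Cruz 1995), Proc.
Sympos. Pure Math., vol.~62, Part 2, Amer. Math. Soc., 1997, pp.~285--360.

\bibitem[DM98]{DM98}
O.~Debarre and L.~Manivel, \emph{Sur la vari\'et\'e des espaces lin\'eaires
contenus dans une intersection compl\`ete}, Math. Ann. \textbf{312} (1998),
549--574.

\bibitem[Ein88]{Ein88}
L.~Ein, \emph{Subvarieties of generic complete intersections}, Invent. Math.
\textbf{94} (1988), 163--169.

\bibitem[Lan86]{Lan86}
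S.~Lang, \emph{Hyperbolic and Diophantine analysis}, Bull. Amer. Math. Soc.
(N.S.) \textbf{14} (1986), 159--205.

\bibitem[MM83]{MM83}
S.~Mori and S.~Mukai, \emph{The uniruledness of the moduli space of curves of
genus 11}, Algebraic geometry (Tokyo/Kyoto 1982), Lecture Notes in Math.,
vol.~1016, Springer, 1983, pp.~334--353.

\bibitem[Pac04]{Pac04}
G.~Pacienza, \emph{Subvarieties of general type on a general projective
hypersurface}, Trans. Amer. Math. Soc. \textbf{356} (2004), 2649--2661.

\bibitem[Voi96]{Voi96}
C.~Voisin, \emph{On a conjecture of Clemens on rational curves on
hypersurfaces}, J. Differential Geom. \textbf{44} (1996), 200--213; correction,
ibid. \textbf{49} (1998), 601--611.

\bibitem[Yeo22]{Yeo22}
W.~Yeong, \emph{Algebraic hyperbolicity of very general hypersurfaces in
products of projective spaces}, arXiv:2203.01392, 2022.

\end{thebibliography}

\end{document}
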